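\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,cite,enumerate}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Norm{\mathcal{N}}
\def\Ec{\mathcal{E}}
\def\Hc{\mathcal{H}}
\def\Lc{\mathcal{L}}
\def\dist{\mathsf{d}}
\def\T{^{\mathsf{T}}}
\def\galg{\gamma_{\rm alg}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diag}{Diag}

\title{Computational Optimality of VAMP in Arbitrarily Conditioned Linear Systems: A Reduction from Single-Index Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vector approximate message passing (VAMP) estimates a random vector $x$ from $y=Ax+w$ with a mean squared error (MSE) that is known exactly in the large-system limit, for every right-rotationally invariant $A$. When its state evolution has several fixed points, this MSE can be far above the Bayes risk, and it is conjectured that no efficient algorithm does better. We derive the conjecture from a hardness assumption that contains no threshold. The assumption is that a Gaussian single-index model in dimension $d$, whose labels reveal nothing about the first two moments of the index, cannot be weakly learned in polynomial time from $O(d)$ samples. The number of samples believed to be necessary is at least of order $d^{3/2}$. Our main theorem is an unconditional average-case reduction: any estimator that improves on the MSE of VAMP by a constant can be converted into such a learner. It holds for a broad class of priors, any bounded spectrum, and all but countably many noise levels. Under the assumption, state evolution therefore gives the exact minimum MSE achievable in polynomial time, and adaptive VAMP attains it without knowing the parameters.
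\end{abstract}

\section{Introduction}

Suppose that a vector $x^0\in\R^N$, with i.i.d.\ components of law $\pi$, is to be recovered from
\begin{equation}\label{eq:model}
 y=Ax^0+w,\qquad w\sim\Norm(0,\theta_2^{-1}I),
\end{equation}
where $A$ is a known matrix and $\theta_2>0$ is the noise precision. Compressed sensing, multiuser detection and Bayesian regression all have this form. The posterior mean minimizes the mean squared error (MSE), but it is an $N$-dimensional integral. We ask how small an MSE can be reached in polynomial time.

The best known answer comes from approximate message passing (AMP) \cite{DMM,BM} and its extension to ill-conditioned matrices, vector or orthogonal AMP (VAMP) \cite{RSF,MaPing,Takeuchi}. For right-rotationally invariant $A$, the MSE of VAMP follows a scalar state evolution (SE). Fletcher, Sahraee-Ardakan, Schniter and Rangan \cite{FSSR} showed that the same performance can be reached while the parameters of $\pi$ and the noise precision are being learned. If the SE has one fixed point, its MSE equals the replica prediction for the Bayes risk \cite{TCVS}. That prediction is a theorem for Gaussian matrices \cite{RP,BKMMZ}, and for invariant matrices at high temperature \cite{LFSW}.

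If the SE has several fixed points, VAMP stops at the worst one. The resulting \emph{hard phase} includes sparse recovery at high signal-to-noise ratio over a whole range of sampling rates \cite{KMSSZ}. It is conjectured that no polynomial-time algorithm improves on message passing there; see \cite[Conjecture 1.1]{CM}. The evidence concerns restricted classes of algorithms, such as convex penalties \cite{CM}, first-order methods \cite{CMW} and, for rank-one matrix estimation, low-degree polynomials \cite{MW}. Evidence against all efficient algorithms is usually obtained by reduction from another problem. Such reductions exist for sparse regression \cite{BB,GVV}, but they determine orders of magnitude. We know of none that yields an SE fixed point.

This paper makes three contributions.
\begin{itemize}
\item \emph{Optimality among polynomial-time estimators:} We show (Theorem~\ref{thm:main}) that an estimator whose MSE is below that of VAMP yields a learner for a single-index model of generative exponent at least three, using linearly many samples. Existing lower bounds indicate that this task needs polynomially more samples \cite{DPLB}. A qualitative assumption thus determines the exact computational MSE, and with it the exact location of the algorithmic thresholds (Corollary~\ref{cor:opt}).

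\item \emph{A planted description of the linear model:} We show (Theorem~\ref{thm:contig}) that, around any stable SE fixed point, the data can be simulated up to contiguity by an algorithm that does not know the estimation error. The error enters only as a hidden vector.

\item \emph{Planting a covariance:} The simulation uses a new randomized rotation (Lemma~\ref{lem:plant}). From a random subspace that contains a hidden vector, it produces a basis in which the vector has a prescribed covariance.
\end{itemize}

Several earlier ideas are used. Bandeira, Kunisky and Wein \cite{BKW} converted a negatively spiked Wishart matrix into a Wigner matrix with a vector hidden near its top eigenspace, and Lemma~\ref{lem:plant} is inspired by their construction. For Gaussian disorder, Kac--Rice formulas and planted models for message-passing fixed points appear in \cite{FMM,Huang}, and nondegeneracy of the fixed point in regression is proved in \cite{CFLM}. Our passage from approximate to exact fixed points is in the spirit of \cite{HS}.

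The reduction is unconditional, but the lower bound on the MSE is not. It rests on Hypothesis~\ref{hyp}, as any present-day lower bound against all polynomial-time algorithms must rest on some assumption.

\section{VAMP in the Large System Limit}

\subsection{Large System Limit}\label{sec:lsl}

We follow the setting of \cite{RSF,FSSR}. Let $A=USV\T\in\R^{N\times N}$, where $U$ is orthogonal, $S$ is diagonal, both are deterministic, and $V$ is Haar distributed. Rectangular matrices are included by padding with zeros. The entries of $\theta_2S^2$ are bounded uniformly in $N$, and their empirical distribution converges to that of a nonconstant variable $\Lambda\geq0$. The singular values may be arbitrarily small or zero. We also allow $U,S$ to be random and independent of $V$, provided that they can be sampled efficiently and satisfy these conditions almost surely. This covers i.i.d.\ Gaussian matrices.

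The prior $\pi$ is sub-Gaussian, and is neither Gaussian nor a point mass. Define
\[
 \psi_\gamma(b)=\log\int e^{bx-\gamma x^2/2}\,\pi(dx).
\]
For $X\sim\pi$ and an independent $G\sim\Norm(0,1)$, the mean and variance of $X$ given $b=\gamma X+\sqrt\gamma\,G$ are $\psi_\gamma'(b)$ and $\psi_\gamma''(b)$. We assume that $\psi_\gamma''$ and $\psi_\gamma'''$ are bounded for each $\gamma>0$. This holds for priors of bounded support and for finite mixtures of Gaussians and point masses, such as the Bernoulli--Gaussian prior. In the excluded cases of a Gaussian prior or a constant $\Lambda$, there is no hard phase.

\subsection{State Evolution Equations}

With matched denoisers, the two error functions and the SE map are
\begin{gather*}
 \Ec_1(\gamma)=\E\,\psi_\gamma''(\gamma X+\sqrt\gamma\,G),\qquad \Ec_2(\gamma)=\E\,(\Lambda+\gamma)^{-1},\\
 \Gamma_i(\gamma)=1/\Ec_i(\gamma)-\gamma,\qquad F=\Gamma_2\circ\Gamma_1 .
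\end{gather*}
One has $\Ec_1'=-\E(\psi_\gamma'')^2$ \cite{GWSV}. The maps $\Gamma_i$ are positive and nondecreasing, and $F\leq\E\Lambda$. Started with no information, VAMP has asymptotic MSE $\Ec_1(\gamma_{1k})$ at iteration $k$, where $\gamma_{10}=0$ and $\gamma_{1,k+1}=F(\gamma_{1k})$ \cite{RSF}. Set
\[
 \galg=\inf\{\gamma\geq 0:F(\gamma)\leq\gamma\},\qquad \gamma_+=\inf\{\gamma\geq0:F(\gamma)<\gamma\}.
\]
Then $\gamma_{1k}\to\galg$. Since $F$ is strictly increasing in $\theta_2$, the intervals $[\galg,\gamma_+]$ for different values of $\theta_2$ are disjoint. Hence $\galg=\gamma_+$ for all but countably many $\theta_2$. The exceptions are the thresholds at which the MSE of VAMP jumps.

\section{Optimality Among Polynomial-Time Estimators}

\subsection{Single-Index Models}

Algorithms in this paper are randomized and may use advice of polynomial size that depends on the dimension. They work with real numbers. Gaussian draws and evaluations of fixed scalar functions have unit cost, and standard matrix factorizations have polynomial cost.

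In a single-index model, a unit vector $u\in\R^d$ is drawn uniformly. One observes i.i.d.\ samples $(z_i,\ell_i)$, where $z_i\sim\Norm(0,I_d)$ and the label $\ell_i$ is drawn from a channel $P(\cdot\,|\,u\T z_i)$ that does not depend on $d$.

\begin{definition}
A channel is \emph{bounded} if $P(d\ell\,|\,t)\leq C\mu(d\ell)$ for all $t$, with a constant $C$ and a probability measure $\mu$. It has \emph{generative exponent at least three} if, for $T\sim\Norm(0,1)$ and $\ell\sim P(\cdot\,|\,T)$,
\[
 \E[T\,|\,\ell]=0,\qquad \E[T^2\,|\,\ell]=1.
\]
\end{definition}

\begin{hypothesis}\label{hyp}
Fix a bounded channel of generative exponent at least three, and fix $\alpha<\infty$. If a polynomial-time algorithm is given $\lfloor\alpha d\rfloor$ samples and returns a unit vector $\hat u$, then $\E(\hat u\T u)^2\to0$ as $d\to\infty$.
\end{hypothesis}

The generative exponent was introduced by Damian, Pillaud-Vivien, Lee and Bruna \cite{DPLB}. When it is at least three, their lower bounds for statistical query and low-degree algorithms require at least order $d^{3/2}$ samples. Hypothesis~\ref{hyp} asks only that $O(d)$ samples do not suffice. Closely related problems also have statistical query \cite{DKS} and sum-of-squares \cite{GJJPR} lower bounds. Boundedness excludes the nearly exact labels that lattice methods exploit \cite{ZSWB}.

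\subsection{Main Result}

\begin{theorem}\label{thm:main}
Consider \eqref{eq:model} under the assumptions of Section~\ref{sec:lsl}. Suppose that an estimator $\hat x=\hat x(A,y)$ satisfies, for some $\Delta>0$,
\begin{equation}\label{eq:beat}
 \limsup_{N\to\infty}\ \Pr\Big(\tfrac1N\|\hat x-x^0\|^2\leq\Ec_1(\gamma_+)-\Delta\Big)>0 .
\end{equation}
Then there are a bounded channel of generative exponent at least three, a constant $\alpha$, and an algorithm that uses $\lfloor\alpha d\rfloor$ samples and achieves $\limsup_{d}\E(\hat u\T u)^2>0$. The algorithm calls $\hat x$ once, in dimension $N=O(d)$, and otherwise runs in polynomial time.
\end{theorem}

\begin{corollary}\label{cor:opt}
Under Hypothesis~\ref{hyp}, every polynomial-time estimator satisfies
\[
 \liminf_{N\to\infty}\tfrac1N\E\|\hat x-x^0\|^2\geq\Ec_1(\gamma_+).
\]
For all but countably many $\theta_2$, the right side equals the limiting MSE $\Ec_1(\galg)$ of VAMP.
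\end{corollary}

The corollary follows because, by Markov's inequality, an estimator that violates it satisfies \eqref{eq:beat}. It applies to convex and nonconvex optimization, Monte Carlo methods and neural networks alike, whenever they run in polynomial time. The estimator may know $\pi$ and $\theta_2$. Under the conditions of \cite[Theorems 2 and 4]{FSSR}, adaptive VAMP with auto-tuning has the same SE as VAMP, so it is optimal in this class without that knowledge.

Since the reduction makes a single call, it also transfers stronger assumptions. If the single-index problem needs exponential time, then so does any improvement on VAMP.

\section{The Reduction}

We write $\tau(M)=N^{-1}\tr M$, and $\phi_R$ for the density of $\Norm(0,R)$. Scalar functions act on vectors componentwise. Constants $C,c>0$ do not depend on $N$, and ``w.h.p.'' means with probability tending to one. From now on we write $x$ for $x^0$.

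\subsection{Passing to a Stable Fixed Point}\label{sec:stable}

Replacing $\Lambda$ by $\Lambda+\epsilon$ changes the SE map to $F_\epsilon(\gamma)=\epsilon+\Gamma_2(\epsilon+\Gamma_1(\gamma))$. Since $\partial_\epsilon F_\epsilon\geq1$, the equation $F_\epsilon(\gamma)=\gamma$ defines a $C^1$ function $\epsilon(\gamma)$ near $\gamma_+$. It vanishes at $\gamma_+$ and is positive at points arbitrarily close on the right. By the mean value theorem, there is a $\gamma_1$ arbitrarily close to $\gamma_+$ with $\epsilon(\gamma_1)>0$ and $\epsilon'(\gamma_1)>0$. The second inequality says that
\[
 \kappa:=F_{\epsilon(\gamma_1)}'(\gamma_1)<1.
\]
Fix such a $\gamma_1$, and put $\gamma_2=\Gamma_1(\gamma_1)$, $\eta=\gamma_1+\gamma_2=1/\Ec_1(\gamma_1)$ and $a=\gamma_2/\gamma_1$. Choose $\epsilon_N\to\epsilon(\gamma_1)$ so that
\[
 J=\theta_2A\T A+\epsilon_NI=V\Diag(\lambda)V\T,\qquad B=\eta(J+\gamma_2I)^{-1}-I=VB_0V\T
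\]
satisfy $\tau(B)=0$.

We work with the more informative data $(J,h)$, where $h\sim\Norm(Jx,J)$ given $(x,J)$. These data generate the original ones. Draw $V$ uniformly among the orthogonal matrices with $J=V\Diag(\lambda)V\T$, and set
\begin{equation}\label{eq:degrade}
 A=USV\T,\qquad y=AJ^{-1}h+w',\qquad w'\sim\Norm(0,\theta_2^{-1}I-AJ^{-1}A\T).
\end{equation}
Then $(x,A,y)$ has the law of \eqref{eq:model}.

Let $m=\psi_{\gamma_1}'(b)$. A fixed point of VAMP with precisions $\gamma_1,\gamma_2$ is a solution $b\in\R^N$ of
\begin{equation}\label{eq:fixed}
 h=\Phi(b):=b+(J-\gamma_1I)\,m .
\end{equation}
Define the normalized score, error and variance,
\begin{equation}\label{eq:sed}
 s=\sqrt{\frac{\eta}{\gamma_1\gamma_2}}\,(b-\gamma_1m),\qquad e=\sqrt\eta\,(x-m),\qquad D=\eta\,\psi_{\gamma_1}''(b)-1 .
\end{equation}
For a vector $b$, we regard $D$ as a diagonal matrix. In the \emph{scalar model} $b=\gamma_1X+\sqrt{\gamma_1}\,G$, we have
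\[
 \E[e|b]=0,\qquad \E[e^2|b]=1+D,\qquad \E D=0,\qquad \E s^2=1 .
\]
Put $\kappa_1=\E D^2$ and $\kappa_2=\lim\tau(B^2)$. These are the slopes of the two factors of $F_\epsilon$, so $\kappa=\kappa_1\kappa_2$. Both $I+B$ and $I-aB=(J/\gamma_1)(I+B)$ are uniformly positive definite. In particular $a\kappa_2<1$, because $\tau((I+B)(I-aB))=1-a\tau(B^2)$.

\subsection{The Channel}

The hidden vector will be a noisy version of $e$. Fix a small $\sigma>0$, put $\rho=\sqrt{1-\sigma^2}$, and add to the scalar model
\[
 t=\rho e+\sigma G',\qquad G'\sim\Norm(0,1)\ \text{independent}.
\]
The variable $t$ is centered given $b$, but its conditional variance takes a continuum of values. An additional label reduces these to finitely many. Let $\bar\omega=\eta\sup\psi_{\gamma_1}''\geq1$, and let $p$ be the density of $b$.

\begin{lemma}\label{lem:channel}
There are levels $\omega_1,\dots,\omega_L\in(0,\bar\omega+1]$ and a random class $j\in\{1,\dots,L\}$, drawn conditionally on $(b,t)$ and taking each value with positive probability, such that:
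\begin{enumerate}[(i)]
\item $\E[t\,|\,b,j]=0$ and $\E[t^2\,|\,b,j]=\omega_j$;
\item $\E(\omega_j-1-D)^2\leq C\sigma^4$, with $C$ independent of $\sigma$;
\item the joint density $q(b,j,T)$ of $(b,j,t/\sqrt{\omega_j})$ is at most $C_\sigma\, p(b)\phi_1(T)$.
\end{enumerate}
\end{lemma}

Define a channel as follows. On input $T$, it returns $(b,j)$ with density $p_0\,q(b,j,T)/\phi_1(T)$, and returns the symbol $\varnothing$ otherwise. By (iii), this is a bounded channel if $p_0>0$ is small. By (i), a Gaussian input has mean zero and variance one given $(b,j)$. By subtraction the same holds given $\varnothing$. The generative exponent is therefore at least three.

\subsection{Planting a Covariance}

Let $\Hc=\Hc_1\oplus\dots\oplus\Hc_L$ be a Euclidean space with $n_j=\dim\Hc_j\in[cN,N]$. Let $\Omega$ act as multiplication by $\omega_j$ on $\Hc_j$, and let $dO$ be Haar measure on the group $\mathcal O=\prod_j O(\Hc_j)$. The following procedure takes a constant $\zeta>0$, a covariance $\Sigma\succeq2\zeta I$ on $\Hc$, and linear maps $W_j:\R^d\to\Hc_j$.
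\begin{enumerate}
\item Draw independent matrices $Y^0$ and $\Xi$, each with $d$ i.i.d.\ columns, of laws $\Norm(0,\Sigma-\zeta I)$ and $\Norm(0,\zeta I)$ respectively. Let $\Pi_j$ project $\Hc_j$ onto the column space of the block $Y_j^0$. Put $Y_j^1=Y_j^0+\Pi_j\Xi_j$.
\item Put $G_j=W_j\T W_j-(Y_j^1)\T Y_j^1$. Abort unless every $G_j$ is positive definite.
\item Draw a uniform isometry $E_j:\R^d\to\ker\Pi_j$, and put $Y_j=Y_j^1+E_jG_j^{1/2}$. Then $Y_j\T Y_j=W_j\T W_j$.
\item Return $O=\bigoplus_jO_j$, where $O_j$ is uniform subject to $O_jY_j=W_j$.
\end{enumerate}

\begin{lemma}\label{lem:plant}
There is an $\epsilon_1>0$, depending only on $\zeta$ and the levels, with the following property. Let $d\leq\epsilon_1\min_jn_j$, and fix a unit vector $u$ and vectors $t_j\in\Hc_j$. Suppose that $W_ju=t_j$, and that the $W_j$ have independent $\Norm(0,\omega_j)$ entries on $u^\perp$. Suppose also that
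\begin{equation}\label{eq:plantcond}
 2\zeta I\preceq\Sigma\preceq\zeta^{-1}I,\qquad |\tr\Sigma_{jj}-n_j\omega_j|\leq K\sqrt N,\qquad \big|\|t_j\|^2-n_j\omega_j\big|\leq K\sqrt N .
\end{equation}
Then, uniformly over measurable $\varphi:\mathcal O\to[0,1]$, the output satisfies
\[
 \int\varphi(O')\,\frac{\phi_\Sigma}{\phi_\Omega}(O'{}\T t)\,dO'\leq C_K\big(\E\,\varphi(O)+o(1)\big),\qquad t=(t_1,\dots,t_L).
\]
\end{lemma}

The procedure sees neither $u$ nor $t$. Even so, $O\T t$ behaves like a draw from $\Norm(0,\Sigma)$ conditioned on its block norms. The reason is that step 3 repairs the Gram matrices by changing only the lengths of independent noise vectors. Lemmas~\ref{lem:channel} and~\ref{lem:plant} are proved in Appendix~\ref{app:lemmas}.

\subsection{Simulating the Linear System}

Algorithm~\ref{alg} combines these steps. It uses $d=\lfloor\epsilon_0N\rfloor$ and $\lceil2N/p_0\rceil$ samples, where the constants $\epsilon_0$ and $\zeta$ are fixed in Appendix~\ref{app:contig}. Its hidden vector is $t=Wu$. W.h.p.\ there are enough samples for the first step, and the triples $(b_n,j_n,t_n)$ are then i.i.d.\ from the scalar model.

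\begin{algorithm}[t]
\caption{Single-index learning from an estimator $\hat x$}\label{alg}
\begin{algorithmic}[1]
\STATE Keep the first $N$ samples whose label is not $\varnothing$, and call them $(z_n,(b_n,j_n))$. Let $W$ have rows $\sqrt{\omega_{j_n}}\,z_n\T$, and let $\Omega=\Diag(\omega_{j_n})$. Compute $m$ and $s$ from $b$.
\STATE Draw $g\sim\Norm(0,I-aB_0)$, and draw $V_0$ uniformly subject to $V_0g/\|g\|=s/\|s\|$. Put $J_0=V_0\Diag(\lambda)V_0\T$.\label{line:J0}
\STATE Let $\Hc_j$ consist of the vectors supported on class $j$ and orthogonal to $s$. Let $\Sigma^{-1}$ be the compression to $\Hc=\bigoplus_j\Hc_j$ of $\Omega^{-1}+(I+\rho^{-2}V_0B_0V_0\T)^{-1}-I$.\label{line:Sigma}
\STATE Run the planting procedure on $\Sigma$ and the projections $W_j$ of $W$ onto $\Hc_j$. Extend its output $O$ by the identity on $\Hc^\perp$.
\STATE Put $J=OJ_0O\T$ and $h=\Phi(b)$. Form $(A,y)$ by \eqref{eq:degrade}.
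\STATE Return the unit vector $\hat u$ in the direction of $W\T(\hat x(A,y)-m)$. If any step is undefined, return a fixed unit vector.
\end{algorithmic}
\end{algorithm}

Recall that laws $\P_N$ are \emph{contiguous} to laws $\Q_N$ if $\Q_N(\mathcal S_N)\to0$ implies $\P_N(\mathcal S_N)\to0$.

\begin{theorem}\label{thm:contig}
Let $\delta>0$ and $\sigma>0$ be sufficiently small. The model $(x,J,h)$ can be extended by random vectors $(b,j,t)$ so that, w.h.p.,
\begin{equation}\label{eq:ext}
 h=\Phi(b),\qquad \big|\|e\|^2-N\big|\leq C\delta N,\qquad \|t-e\|\leq C\sigma\sqrt N ,
\end{equation}
where $C$ does not depend on $\delta$ or $\sigma$. For suitable $\epsilon_0$ and $\zeta$, the law of $(b,j,t,J)$ in this extension is contiguous to its law in Algorithm~\ref{alg}.
\end{theorem}

The proof occupies Appendices~\ref{app:int} through~\ref{app:contig}. The condition $\kappa<1$ is what keeps the covariance $\Sigma$ bounded. This is how the exact threshold enters, although Hypothesis~\ref{hyp} has none.

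\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\gamma_1$ so that $1/\eta\geq\Ec_1(\gamma_+)-\Delta/2$, and put $\hat e=\sqrt\eta\,(\hat x-m)$. On the event in \eqref{eq:beat}, we have $\|\hat e-e\|^2\leq(1-\eta\Delta/2)N$. If $\delta$ and $\sigma$ are small, \eqref{eq:ext} then gives
\begin{equation}\label{eq:success}
 \|\hat e-t\|^2\leq(1-\eta\Delta/4)\|t\|^2,\qquad \|t\|^2\geq N/2 .
\end{equation}
Whether \eqref{eq:success} holds is determined by $(b,t,J)$ and by independent randomness in \eqref{eq:degrade} and in $\hat x$. By contiguity, its probability in Algorithm~\ref{alg} does not tend to zero. On this event $\hat e\neq0$ and $\hat e\T t\geq c\|\hat e\|\sqrt N$. Also $\|W\|\leq C\sqrt N$ w.h.p. Therefore
\[
 \hat u\T u=\frac{\hat e\T Wu}{\|W\T\hat e\|}\geq\frac{\hat e\T t}{\|W\|\,\|\hat e\|}\geq c'
\]
with probability that does not tend to zero. The advice supplies $U$, $S$ and a successful value of $N$ for infinitely many $d$. If $U,S$ are random, the algorithm samples them. Contiguity then holds conditionally on almost every sequence, and hence also after averaging.
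\end{proof}

\section{Conclusions}

State evolution describes one algorithm. Under Hypothesis~\ref{hyp}, its fixed point is also the limit of all efficient estimation in right-rotationally invariant linear systems, including throughout the hard phase. The proof shows that what remains unknown at a stable fixed point is a hidden vector about which the first two moments carry no information. The result requires a fixed positive noise level. It leaves open whether the hypothesis can be derived from a worst-case assumption, and whether a similar reduction exists for structured matrices such as subsampled Fourier transforms.

\appendices

\section{Gaussian and Haar Integrals}\label{app:int}

Only the law of $J$ matters, so we take $V$ to be Haar on $SO(N)$. We use two standard facts.
\begin{enumerate}[(H1)]
\item If $f$ is $K$-Lipschitz on $SO(N)$ in the Frobenius norm, then $\E e^{r(f-\E f)}\leq e^{Cr^2K^2/N}$ for all real $r$ \cite[Chapter 5]{Meckes}.
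\item If $V$ is conditioned on the images of $k$ vectors, it can be coupled to an unconditioned $V'$ with $\operatorname{rank}(V-V')\leq2k+1$. To see this, multiply $V'$ by a rotation of a $(2k+1)$-dimensional subspace that corrects the $k$ images.
\end{enumerate}

Write $\Lc_R=\phi_R/\phi_I$. Let $\E_0$ denote expectation when $(x_n,b_n,t_n,j_n)$ are i.i.d.\ from the scalar model and $J$ is independent of them. Put $\hat s=b-\gamma_1m$. Then $\Phi(b)-Jx=\hat s-J(x-m)$ and $b-\gamma_1x=\hat s-\gamma_1(x-m)$. Expanding the two Gaussian exponents, whose cross terms agree, gives
\begin{equation}\label{eq:identity}
 \frac{\phi_J(\Phi(b)-Jx)}{\det(I+B)}=\phi_{\gamma_1I}(b-\gamma_1x)\,\Lc_{I-aB}(s)\,\Lc_{I+B}(e).
\end{equation}
Moreover $\nabla\Phi=(I+B)^{-1}(I-BD)$. The area formula therefore yields, for $\varphi\geq0$,
\begin{equation}\label{eq:KR}
 \E\sum_{b:\,\Phi(b)=h}\varphi(x,b,J)=\E_0\Big[|\det(I-BD)|\,\Lc_{I-aB}(s)\,\Lc_{I+B}(e)\,\varphi\Big].
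\end{equation}

For two vectors, let $M(v_1,v_2)=N^{-1}[v_1\ v_2]\T[v_1\ v_2]-I_2$.

\begin{lemma}\label{lem:sph}
Let $R_1,R_2$ be functions of $J$ with $cI\preceq R_i\preceq CI$ and $\tau(R_i)=1$. Put $\nu_{ik}=\tau(R_iR_k)$. If $M=M(v_1,v_2)$ is sufficiently small, then
\[
 \E_V\big[\Lc_{R_1}(v_1)\Lc_{R_2}(v_2)\big]\leq C\exp\Big(\frac N4\sum_{i,k}M_{ik}^2\big(1-\nu_{ik}^{-1}\big)+CN\|M\|^3\Big).
\]
\end{lemma}

\begin{proof}
This is a local form of the spherical integral asymptotics of \cite{GM}. The pair $V\T[v_1\ v_2]$ is uniform given its Gram matrix. The expectation is thus $f_R(M)/f_I(M)$, where $f_R$ is the density of $M(g_1,g_2)$ for independent $g_i\sim\Norm(0,V\T R_iV)$, and $f_I$ is the density for standard Gaussian vectors. The Wishart formula gives
\[
 f_I(M)\geq cN^{3/2}\exp\big(-\tfrac N4\|M\|_F^2-CN\|M\|^3\big).
\]
For $f_R$, tilt by $\exp(N\tr(\Theta M(g_1,g_2)))$ with $\Theta_{ik}=M_{ik}/(2\nu_{ik})$. The logarithm of the normalizing constant is $N\sum\nu_{ik}\Theta_{ik}^2+O(N\|\Theta\|^3)$. Hence $f_R(M)$ is the tilted density times $\exp(-\frac N4\sum M_{ik}^2/\nu_{ik}+O(N\|M\|^3))$. Under the tilt, the $N$ rows of $[g_1\ g_2]$ are independent Gaussians with covariances bounded below. The characteristic function at $\xi$ is then at most $(1+c\|\xi\|^2/N^2)^{-N/4}$ in modulus, so the tilted density is at most $CN^{3/2}$.
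\end{proof}

\section{The Jacobian of the Fixed Point Equation}\label{app:jac}

For symmetric $B\succ-I$ and $D\succeq-I$, define
\[
 H(B,D)=I+(I+D)^{1/2}\big((I+B)^{-1}-I\big)(I+D)^{1/2}.
\]
Since $I-BD=(I+B)\big[I+((I+B)^{-1}-I)(I+D)\big]$, we have
\[
 \det(I-BD)=\det(I+B)\det H(B,D).
\]
By the Woodbury identity, a bound on either of $H^{-1}$ and $(I-BD)^{-1}$ gives a bound on the other, provided that $B$, $D$ and $(I+B)^{-1}$ are bounded.

\begin{lemma}\label{lem:haar}
Let $B=VB_0V\T$. Suppose that $B_0$ and $D$ are deterministic, symmetric and bounded in norm, with $I+B_0\succeq cI$, $I+D\succeq0$ and $\tau(B^2)\tau(D^2)\leq1-c$. If $|\tau(B)|$ and $|\tau(D)|$ are below a small constant, the following hold uniformly.
\begin{enumerate}[(a)]
\item $H(B,D)\succeq c'I$ w.h.p.
\item If $\tau(B)=0$, there is a number
\[
 \Psi=-\frac{\tau(B^2)\,\tau(D)^2}{2(1-\tau(B^2)\tau(D^2))}+O(|\tau(D)|^3)
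\]
such that $\log|\det(I-BD)|=N\Psi+O_P(1)$ and $\E\det(I-BD)^2\leq Ce^{2N\Psi}$. The last bound also holds if $V$ is conditioned on the images of two vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We first claim that if $X_1,X_2\succeq cI$ are deterministic with $\tau(X_i^{-1})\leq g$, then $X_1+VX_2V\T\succeq(1/g-\epsilon)I$ w.h.p., for each $\epsilon>0$. Pass to a subsequence along which the two spectral laws converge on $[c,\infty]$. After conjugating by another Haar matrix, we may give the summands the ordered eigenvectors of independent GOE matrices $Z_1,Z_2$. Lowering and smoothing the quantile functions gives bounded continuous functions $f_i\geq c$ such that $f_i(Z_i)$ lies below the $i$th summand w.h.p., and $1/f_i$ has semicircle mean at most $g+\epsilon$.

By \cite{Schultz}, norms of polynomials in independent GOE matrices converge to those of the same polynomials in free semicircular elements $\varsigma_1,\varsigma_2$. It thus suffices to bound $f_1(\varsigma_1)+f_2(\varsigma_2)$ from below, which we do as in \cite{Lehner}. On the free product Hilbert space, let $P_i$ project onto the words that do not begin in the $i$th factor. Cauchy--Schwarz gives $f_i(\varsigma_i)\succeq P_i/(g+\epsilon)$, and $P_1+P_2\succeq I$. The claim follows since $\epsilon$ is arbitrary.

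By continuity we may assume $D\succ-I$. For small $r>0$, put $r_1=r/(1+\tau(D^2))$ and $r_2=r/(1+\tau(B^2))$. Apply the claim to $(I+D)^{-1}-r_1I$ and $(I+B_0)^{-1}-r_2I$. We can take $g=1+r+O(r^2+|\tau(B)|+|\tau(D)|)$, and
\[
 r_1+r_2-r=\frac{r\,(1-\tau(B^2)\tau(D^2))}{(1+\tau(B^2))(1+\tau(D^2))}.
\]
Hence $(I+D)^{-1}+(I+B)^{-1}-I\succeq c''I$ w.h.p., which means $H\succeq c''(I+D)$. Also $H\succeq I-(I+D)$. A convex combination of these two bounds proves (a).

(b) Suppose first that $\tau(D)=0$, and take $D$ diagonal. Let $\mathsf e_k$ denote the elementary symmetric functions of the eigenvalues. Expanding in principal minors, as in \cite{MSS}, gives
\[
 \E\det(I-BD)=\sum_{k=0}^N(-1)^k\,\mathsf e_k(B)\,\mathsf e_k(D)\Big/\binom Nk .
\]
By the arithmetic--geometric mean inequality, $|\det(I+zB)|^2\leq(1+|z|^2\tau(B^2))^N$ for complex $z$. Cauchy's estimate then gives
\[
 \mathsf e_k(B)^2\leq\tau(B^2)^k\inf_{r>0}r^{-k}(1+r)^N\leq C\sqrt{k+1}\,\binom Nk\tau(B^2)^k,
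\]
and likewise for $D$. So the $k$th term is at most $C\sqrt{k+1}\,(1-c)^{k/2}$ in modulus. For fixed $k$, Newton's identities show that $\mathsf e_k(B)=o(N^{k/2})$ if $k$ is odd, and that $\mathsf e_{k}(B)=(-N\tau(B^2)/2)^{k/2}/(k/2)!+o(N^{k/2})$ if $k$ is even. Each term thus has nonnegative lower limit, and
\[
 1-o(1)\leq\E\det(I-BD)\leq C.
\]

Let $\mathcal J=\log\det(I+B)+\sum_n\log\max(|\lambda_n(H)|,c')$. Then $e^{\mathcal J}\geq|\det(I-BD)|$ always, and $e^{\mathcal J}=\det(I-BD)$ w.h.p.\ by (a). The function $\mathcal J$ is $C\sqrt N$-Lipschitz in $V$, so (H1) gives it sub-Gaussian fluctuations of constant size. By Cauchy--Schwarz, $\E\det(I-BD)=(1-o(1))\E e^{\mathcal J}$. Therefore $\E\mathcal J=O(1)$, and both claims follow. By interlacing, a perturbation of $V$ of bounded rank changes $\mathcal J$ by $O(1)$. With (H2), this gives the conditional bound.

For general $D$, put $g=1+r_1+r_2$ and define $D',B'$ by
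\[
 I+D'=g(I+D)\big(I+r_1(I+D)\big)^{-1},\qquad I+B'=g(I+B)\big(I+r_2(I+B)\big)^{-1}.
\]
Direct multiplication gives $\det(I-BD)=e^{N\Psi(r)}\det(I-B'D')$, where
\[
 \Psi(r)=\tau\log\big(I+r_1(I+D)\big)+\tau\log\big(I+r_2(I+B)\big)-\log g .
\]
The gradient of $\Psi$ is $(\tau(D'),\tau(B'))/g$, which equals $(\tau(D),0)$ at the origin. The Hessian there is
\[
 \begin{pmatrix}-\tau(D^2)-2\tau(D)&1\\1&-\tau(B^2)\end{pmatrix},
\]
which is uniformly invertible. So there is a critical point $r=O(|\tau(D)|)$, and its critical value has the stated expansion. At that point $B'$ and $D'$ are traceless, and the first case applies.
\end{proof}

We now return to the matrices $B$ and $D=D(b)$ of Section~\ref{sec:stable}. For given $x$ and $J$, define
\[
 \dist(b)=\mathsf W_2\Big(\frac1N\sum_n\delta_{(x_n,b_n)},\ \mathrm{Law}(X,b)\Big)+\Big\|\frac1N[s\ e]\T B[s\ e]-\Diag(-a\kappa_2,\kappa_2)\Big\| ,
\]
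where $\mathsf W_2$ is the Wasserstein distance and the limiting law is that of the scalar model. This depends on $V$ only through $V\T[s\ e]$. The maps in \eqref{eq:sed} are Lipschitz. Hence $\dist(b)\leq\delta\leq1$ implies that $\|M(s,e)\|$, $|\tau(D)|$ and $|\tau(D^2)-\kappa_1|$ are at most $C\delta$. Where it is bounded, $\dist$ is $C/\sqrt N$-Lipschitz in $b$.

Given a constant $c_1$, call $b$ \emph{$r$-regular} if $H(B,D')\succeq c_1I$ for every diagonal $D'$ with entries in $[-1,\bar\omega]$ and $\tau((D'-D(b))^2)\leq r^2$.

\begin{lemma}\label{lem:regular}
There are $c_1,\delta_1>0$ such that the following holds for large $N$. Fix $x$, $b$ and the value of $V\T[s\ e]$, with $\dist(b)\leq\delta_1$. Then $b$ is $\delta_1$-regular with conditional probability at least $1-e^{-c_1N}$.
\end{lemma}

\begin{proof}
Consider first any sequence of such data, together with matrices $D'$, for which $\dist(b)\to0$ and $\tau((D'-D(b))^2)\to0$. We show that $H(B,D')\succeq cI$ w.h.p.

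Let $\Pi$ project onto the span of $s$ and $e$. Convergence in $\mathsf W_2$ makes $s_n^2$ and $e_n^2$ uniformly integrable. In the normalized basis $(s,e)$, the compressions of $D'$ and $B$ to this span therefore converge to
\[
 \Diag(\chi,\kappa_1)\quad\text{and}\quad\Diag(-a\kappa_2,\kappa_2),\qquad \chi:=\E[s^2D]\geq-1 .
\]
Their product has eigenvalues $-a\kappa_2\chi<1$ and $\kappa<1$. Let $B_\perp$ and $D_\perp$ be the compressions to the orthogonal complement, extended by zero. Conditionally, $B_\perp$ is Haar rotated there. Apply Lemma~\ref{lem:haar}(a) to $zB_\perp$ for $z$ in a fine finite grid of $[0,1]$. It follows that $(I-zB_\perp D_\perp)^{-1}$ is bounded w.h.p.\ on a fixed complex neighborhood of $[0,1]$. Since $BD'-B_\perp D_\perp$ has bounded rank and norm, the function
\[
 f_N(z)=\det(I-zBD')/\det(I-zB_\perp D_\perp)
\]
is analytic and bounded on that neighborhood.

Expand $\tr(BD')^k$ by inserting $\Pi+(I-\Pi)$ between consecutive factors. Apart from the two pure terms, each term contains a factor $v\T O^{\pm1}X_1O^{\mp1}X_2\cdots O^{\pm1}v'$. Here $O$ is Haar on the complement, its exponents alternate, $v$ and $v'$ are bounded and deterministic, and the $X_i$ are bounded and deterministic with $\tau(X_i)\to0$. Such a factor tends to zero in probability. Indeed, evaluate it from the right. Each product with $O^{\pm1}$ gives a fresh uniform vector, up to $o(1)$. Its image under the next $X_i$ is asymptotically orthogonal to that vector and to all earlier ones, so the following product is again fresh.

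We have thus identified the limiting Taylor coefficients of $\log f_N$ at zero. By Vitali's theorem,
\[
 f_N(z)\to(1-z\kappa)(1+za\kappa_2\chi)
\]
in probability, uniformly on $[0,1]$. The limit is positive there. Hence $(I-zBD')^{-1}$ and $H(zB,D')^{-1}$ are bounded on $[0,1]$ w.h.p., by constants that do not depend on the sequence. Since $H(0,D')=I$, continuity gives $H(B,D')\succeq cI$.

Arguing by contradiction, there is a $\delta_1>0$ such that, for large $N$ and each admissible $D'$, this bound holds with probability at least $1/2$. The smallest eigenvalue is Lipschitz in $V$. By (H1) on the stabilizer $SO(N-2)$, it falls below $c/2$ with probability at most $e^{-c_2N}$, where $c_2$ does not decrease as $\delta_1$ is reduced.

Finally, $H$ is uniformly continuous in $D'$ in operator norm. An admissible $D'$ differs from $D(b)$ by more than $\epsilon$ in at most $(\delta_1/\epsilon)^2N$ entries. For fixed $\epsilon$ and small $\delta_1$, the admissible matrices therefore have a $2\epsilon$-net of size at most $e^{c_2N/2}$. A union bound completes the proof.
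\end{proof}

\section{Existence of a Fixed Point}\label{app:root}

The fixed point need not be computable, so we may start VAMP from side information. Let $b^0=\gamma_1x+\sqrt{\gamma_1}\,g$ with an independent standard Gaussian vector $g$, and iterate
\begin{equation}\label{eq:vamp}
 b^{k+1}=b^k+(I+B)\big(h-\Phi(b^k)\big).
\end{equation}

\begin{lemma}\label{lem:se}
For each $\epsilon>0$ there is a $k$ such that, w.h.p., $\dist(b^k)\leq\epsilon$ and $\|h-\Phi(b^k)\|\leq\epsilon\sqrt N$.
\end{lemma}

\begin{proof}
Write $h=Jx+V\Diag(\sqrt\lambda)\,\xi$ with $\xi$ standard Gaussian, and put $p_k=b^k/\gamma_1-x$. Then \eqref{eq:vamp} is the VAMP recursion
\[
 q_k=V\T\big[(\eta m(b^k)-b^k)/\gamma_2-x\big],\qquad p_{k+1}=V\big[aB_0q_k+(I+B_0)\Diag(\sqrt\lambda)\,\xi/\gamma_1\big].
\]
Its two scalar updates have derivatives $D/a$ and $aB_0$, both of mean zero. We use the SE theorem \cite[Theorem 4]{RSF}, \cite[Theorem 3]{FSSR}, whose stationary form is also given in \cite[Section 2]{LFSW}. It states that the components of $(x,p_0,\dots,p_k)$ and of $(\lambda,\xi,q_0,\dots,q_k)$ converge empirically with second moments. The limits $P_i$ are centered, jointly Gaussian and independent of $X$, with variance $1/\gamma_1$. The limits $Q_i$ are centered, jointly Gaussian and independent of $(\lambda,\xi)$, with variance $1/\gamma_2$.

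For centered jointly Gaussian $P,P'$ of equal variance, the Hermite expansion gives $\E(f(P)-f(P'))^2\leq\E f'(P)^2\,\E(P-P')^2$. Applying this to both updates, and using that $V$ is an isometry, gives
\[
 \E(P_{k+1}-P_k)^2\leq\kappa\,\E(P_k-P_{k-1})^2 .
\]
By \eqref{eq:vamp}, the normalized residual is small for large $k$. Up to a constant multiple of the residual,
\[
 V\T(x-m)=-\frac{\sqrt\lambda\,\xi+\gamma_2q_k}{\lambda+\gamma_2},\qquad V\T(b^k-\gamma_1m)=\gamma_2\,\frac{\sqrt\lambda\,\xi-\lambda q_k}{\lambda+\gamma_2},
\]
with componentwise operations. Given $\lambda$, the limiting components of $V\T s$ and $V\T e$ are thus uncorrelated, with variances $1-aB_0$ and $1+B_0$. This controls the second term of $\dist(b^k)$, and the limit of $(x,p_k)$ controls the first.
\end{proof}

\begin{lemma}\label{lem:root}
For each $\delta>0$, w.h.p.\ there is a solution $b$ of \eqref{eq:fixed} that is $\delta_1/4$-regular and has $\dist(b)\leq\delta$.
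\end{lemma}

\begin{proof}
We may take $\delta\leq\delta_1$ small, and then take $\epsilon$ small relative to $\delta^2$. Let $\mathcal B$ be the set of $b$ that have $\dist(b)\leq\delta$ but are not $\delta_1$-regular. Define
\[
 \mathcal I=\det(I+B)^{-1}\int_{\mathcal B}\phi_{\epsilon I}(h-\Phi(b))\,db .
\]
Averaging over $h$ turns the integrand into $\phi_{J+\epsilon I}(\Phi(b)-Jx)$. On $\mathcal B$ this is at most $e^{C\epsilon N}\phi_J(\Phi(b)-Jx)$. Use \eqref{eq:identity}, then Lemma~\ref{lem:regular} conditionally on $V\T[s\ e]$, and then Lemma~\ref{lem:sph}. The result is
\[
 \E\,\mathcal I\leq C\exp\big((C\epsilon+C\delta^2-c_1)N\big).
\]
Hence $\mathcal I\leq e^{-c_1N/2}$ w.h.p.

Take $b^k$ from Lemma~\ref{lem:se}. It depends on $V$ through $2k$ matrix--vector products. By (H2), there is a copy $B'$ of $B$ that is independent of $b^k$ and has $\operatorname{rank}(B-B')=O(k)$. Put $R=(I-B'D(b^k))^{-1}(I+B')$. By Lemma~\ref{lem:haar}, w.h.p.,
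\[
 \|R\|\leq C,\qquad |\det R|\geq e^{-\epsilon N}\det(I+B),
\]
with $C$ independent of $k$ and $\epsilon$. Moreover $\nabla\Phi(b^k)R-I$ has bounded norm and rank $O(k)$.

Suppose that $b^k$ is not $\delta_1/2$-regular. Substitute $b=b^k+\sqrt\epsilon\,Rg$ in $\mathcal I$, with $g$ a new standard Gaussian vector. This gives
\[
 \mathcal I=\frac{|\det R|}{\det(I+B)}\,\E_g\Big[\exp\Big(\frac{\|g\|^2}2-\frac{\|h-\Phi(b)\|^2}{2\epsilon}\Big);\ b\in\mathcal B\Big].
\]
With probability at least $1/2$ over $g$, we have $\|g\|\leq2\sqrt N$, $\sum_n(Rg)_n^4\leq CN$ and $\|\nabla\Phi(b^k)Rg\|\leq\|g\|+\sqrt{\epsilon N}$. Then $b\in\mathcal B$, because $\dist$ and $D$ are Lipschitz. Since $\psi_{\gamma_1}'''$ is bounded, Taylor's formula also gives $\|h-\Phi(b)\|/\sqrt\epsilon\leq\|g\|+C\sqrt{\epsilon N}$. Thus $\mathcal I\geq\frac12e^{-C\sqrt\epsilon N}$, which contradicts the upper bound when $\epsilon$ is small.

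So $b^k$ is $\delta_1/2$-regular w.h.p. Consequently $\|(\nabla\Phi)^{-1}\|\leq C$ on a ball of radius $c\sqrt N$ around $b^k$. The flow $\dot b=\nabla\Phi(b)^{-1}(h-\Phi(b^k))$, started at $b^k$, moves at most $C\epsilon\sqrt N$ in unit time. It ends at a solution with the stated properties.
\end{proof}

\section{Fluctuations at the Fixed Point}\label{app:fluct}

Let $\nu_{11}=1+a^2\kappa_2$, $\nu_{12}=\nu_{21}=1-a\kappa_2$ and $\nu_{22}=1+\kappa_2$. For a symmetric $2\times2$ matrix $M$ and a scalar $z$, define
\[
 \mathcal V(M,z)=\frac14\sum_{i,k}M_{ik}^2\big(1-\nu_{ik}^{-1}\big)-\frac{\kappa_2z^2}{2(1-\kappa)} .
\]
By Lemmas~\ref{lem:sph} and~\ref{lem:haar}, this is the leading exponent in \eqref{eq:KR}. The next lemma shows that it is smaller than the cost of a fluctuation.

\begin{lemma}\label{lem:quad}
In the scalar model, let $f\neq0$ be square integrable. Put $M=\E[f\,((s,e)\T(s,e)-I_2)]$ and $z=\E[fD]$. Then $\mathcal V(M,z)<\frac12\E f^2$.
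\end{lemma}

\begin{proof}
Use the orthonormal basis $g=(\sqrt a,-1)/\sqrt{1+a}$, $r=(1,\sqrt a)/\sqrt{1+a}$, and write $M_{gr}=g\T Mr$, and so on. The channel noise is $G=(s,e)g$. Put $Z=(s,e)r$. Derivatives with respect to $G$ at fixed $X$ are
\[
 \sqrt{1+a}\,s'=\sqrt a\,(1-D/a),\qquad \sqrt{1+a}\,e'=-(1+D),\qquad Z'=-D/\sqrt a .
\]
Let $\partial^*\varphi=G\varphi-\varphi'$. Gaussian integration by parts shows that $\partial^*G=G^2-1$ and $\partial^*Z=GZ+D/\sqrt a$ are orthogonal, with squared norms $2$ and $1+\kappa_1/a$. Bessel's inequality gives
\begin{equation}\label{eq:q1}
 \E f^2\geq\frac{M_{gg}^2}2+\frac{(M_{gr}+z/\sqrt a)^2}{1+\kappa_1/a}.
\end{equation}
Next, equip symmetric matrices with the inner product $\sum\nu_{ik}\Theta_{ik}\Theta_{ik}'$. The matrices $rr\T$ and $(gr\T+rg\T)/2$ are orthogonal, with squared norms $1$ and $(1+a\kappa_2)/2$. Applying Bessel's inequality to $\widetilde M_{ik}=M_{ik}/\nu_{ik}$ gives
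\begin{equation}\label{eq:q2}
 \sum_{i,k}\frac{M_{ik}^2}{\nu_{ik}}\geq M_{rr}^2+\frac{2M_{gr}^2}{1+a\kappa_2}.
\end{equation}
Finally, $(1+\kappa_1/a)+(1-\kappa)/(a\kappa_2)=(1+a\kappa_2)/(a\kappa_2)$. So Cauchy--Schwarz gives
\begin{equation}\label{eq:q3}
 \frac{(M_{gr}+z/\sqrt a)^2}{1+\kappa_1/a}+\frac{\kappa_2z^2}{1-\kappa}\geq\frac{a\kappa_2}{1+a\kappa_2}M_{gr}^2 .
\end{equation}
Adding the three inequalities with weights $\frac12,\frac14,\frac12$ yields $\mathcal V\leq\frac12\E f^2$.

Suppose that equality holds. By \eqref{eq:q1}, $f=\partial^*\varphi$ with $\varphi=\sqrt{1+a}\,(\mu_1s+\mu_2e/\sqrt a)$ for some $\mu_1,\mu_2$. With $\chi=\E[s^2D]\geq-1$, integration by parts gives
\begin{gather*}
 M_{11}=\frac{2\mu_1(a-\chi)}{\sqrt a},\qquad M_{22}=-\frac{2\mu_2(1+\kappa_1)}{\sqrt a},\qquad M_{12}=\mu_2\Big(1-\frac{\kappa_1}a\Big)-\mu_1(1+\chi),\\
 z=\mu_1\sqrt a\,(\chi+\kappa_1/a),\qquad M_{gr}+z/\sqrt a=(\mu_1+\mu_2)(1+\kappa_1/a).
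\end{gather*}
Equality in \eqref{eq:q3} means $(1-\kappa)(\mu_1+\mu_2)=-\sqrt a\,\kappa_2z$. Equality in \eqref{eq:q2} means $g\T\widetilde Mg=0$. These two conditions simplify to
\[
 (1+a\kappa_2\chi)\mu_1+(1-\kappa)\mu_2=0,\qquad \frac{(1+a\kappa_2\chi)\mu_1}{1+a^2\kappa_2}=\frac{(1-\kappa)\mu_2}{a(1+\kappa_2)} .
\]
Both $1+a\kappa_2\chi$ and $1-\kappa$ are positive. Hence $\mu_1=\mu_2=0$, so $f=0$.
\end{proof}

\begin{lemma}\label{lem:tight}
For small $\delta$, the solution in Lemma~\ref{lem:root} has $\|M(s,e)\|+|\tau(D)|=O_P(N^{-1/2})$.
\end{lemma}

\begin{proof}
Let $\Upsilon=(M(s,e),\tau(D))\in\R^4$. Under $\E_0$, it is an average of i.i.d.\ centered sub-exponential vectors. Let $R$ be their covariance. Taking $f$ linear in these vectors in Lemma~\ref{lem:quad} gives $\mathcal V(R^{1/2}v)\leq(\frac12-c)\|v\|^2$ for all $v$. With a smaller $c$, this remains true after replacing $R$ by $R'=R+c'I$ for a small $c'>0$. Chernoff bounds over a finite net of directions give
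\[
 \Pr\nolimits_0\big(\|R'^{-1/2}\Upsilon\|\geq r\big)\leq Ce^{-(1-c)Nr^2/2}
\]
for all $r$ below a small constant.

Apply \eqref{eq:KR} with $\varphi=e^{\delta N\|\Upsilon\|^2}1\{\dist(b)\leq\delta\}$. Bound the determinant by Lemma~\ref{lem:haar}(b), conditionally on $V\T[s\ e]$, and then use Lemma~\ref{lem:sph}. The right side of \eqref{eq:KR} is at most
\[
 C\,\E_0\Big[\exp\big(N\mathcal V(\Upsilon)+C\delta N\|\Upsilon\|^2\big);\ \|\Upsilon\|\leq C\delta\Big].
\]
By the tail bound, this is bounded in $N$ when $\delta$ is small. Markov's inequality completes the proof.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:channel} and~\ref{lem:plant}}\label{app:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:channel}]
Let $f_b$ be the density of $t$ given $b$. It is centered and has variance $1+\rho^2D\in[\sigma^2,\bar\omega]$. The bound on $\psi_{\gamma_1}''$ gives $\E[e^{re}|b]\leq e^{\bar\omega r^2/2}$ for all $r$. It follows that, uniformly in $b$,
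\[
 f_b(t)\leq C_\sigma e^{-t^2/(2\bar\omega)}\ \text{ on }\R,\qquad f_b(t)\geq c_\sigma\ \text{ on }[-1,1].
\]
We split $f_b$ into nonnegative pieces, one for each class. The class is then drawn with probability proportional to the values of the pieces at $t$.

The first class absorbs the tails. Give it the level $\omega_*=\bar\omega+1$ and the piece
\[
 f_{b,*}=f_b1_{\{|t|>t_0\}}+(\beta_0+\beta_1t)1_{\{|t|\leq1\}}.
\]
Choose the coefficients by
\[
 (2\omega_*-\tfrac23)\beta_0=\int_{|t|>t_0}(t^2-\omega_*)f_b\,dt,\qquad \tfrac23\beta_1=-\int_{|t|>t_0}tf_b\,dt .
\]
Then this piece has mean zero and variance $\omega_*$ after normalization. For large $t_0$ we have $\beta_0\geq|\beta_1|$, and the piece has uniformly small mass and second moment. The remainder $\tilde f=f_b-f_{b,*}$ is centered, is supported on $[-t_0,t_0]$, and is at least $c_\sigma/2$ on $[-1,1]$. Let $\mu$ be its mass and $\tilde\omega$ its normalized variance. For large $t_0$, the variance $\tilde\omega$ is within $\sigma^2/2$ of $1+\rho^2D$.

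Take as the other levels a fine finite grid of $[\sigma^2/4,\bar\omega+1]$. Write $\tilde\omega=\theta\omega^++(1-\theta)\omega^-$ for adjacent levels. Let $\chi_0=\frac{15}8(3t^2-1)1_{\{|t|\leq1\}}$, whose moments of orders $0,1,2$ are $0,0,1$. Assign to the two levels the pieces
\[
 \theta\tilde f+\theta(1-\theta)\mu(\omega^+-\omega^-)\chi_0,\qquad (1-\theta)\tilde f-\theta(1-\theta)\mu(\omega^+-\omega^-)\chi_0 .
\]
They are nonnegative if the grid is fine enough. They are centered, with normalized variances $\omega^+$ and $\omega^-$. After discarding classes of probability zero, this proves (i).

Property (ii) holds once the mesh is at most $\sigma^2$ and the first class has probability at most $\sigma^4$. Property (iii) holds for the first class because $\omega_*\geq\bar\omega$. It holds for the others because their pieces are bounded and supported on $[-t_0,t_0]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:plant}]
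Standard bounds on Gaussian matrices give, w.h.p.,
\[
 \|Y_j^1\|\leq\sqrt{n_j(\omega_j-\zeta)}+C\sqrt d+o(\sqrt N),\qquad s_{\min}(W_j)\geq\sqrt{n_j\omega_j}-C\sqrt d-o(\sqrt N),
\]
where $s_{\min}$ is the smallest singular value. For small $\epsilon_1$, the procedure therefore aborts with probability $o(1)$.

Suppose that it does not abort, and put $v=O\T t$, so that $v_j=Y_ju$. Left multiplication of $W$ by an element of $\mathcal O$ that fixes $t$ preserves the law of $W$ and all its Gram matrices. Given $v$, the output $O$ is thus uniform subject to $Ov=t$. It remains to study the law of $v$.

For $r\in\R_+^L$, let $v_j(r)$ be $Y_j^1u$ plus an independent uniform vector in $\ker\Pi_j$ of squared length $r_j-\|Y_j^1u\|^2$. Define it arbitrarily if this number is negative. Since $u\T G_ju=\|t_j\|^2-\|Y_j^1u\|^2$, the law of $v$ is within $o(1)$ in total variation of that of $v(r)$ at $r_j=\|t_j\|^2$.

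Compare this with $\tilde v=(Y^0+\Xi)u\sim\Norm(0,\Sigma)$. Its $j$th block is $Y_j^1u+(I-\Pi_j)\Xi_ju$. Given $(Y^0,Y^1)$, the second terms are independent, with uniform directions in $\ker\Pi_j$. Their squared lengths have the law $\zeta\chi^2_{n_j-d}$, whose density $g_j$ is at most $C/\sqrt N$.

Let $\mu_r$ be the uniform measure on the product of spheres with squared radii $r_j$. Let $p_\Omega(r)$ be the density of the squared block norms under $\Norm(0,\Omega)$. Disintegrating the law of $\tilde v$ by its block norms gives, for $\varphi\geq0$,
\[
 p_\Omega(r)\int\varphi\,\frac{\phi_\Sigma}{\phi_\Omega}\,d\mu_r=\E\Big[\varphi(v(r))\prod_jg_j\big(r_j-\|Y_j^1u\|^2\big)\Big]\leq CN^{-L/2}\,\E\,\varphi(v(r)).
\]
The identity holds for every $r$, since both sides are continuous in $r$ for bounded continuous $\varphi$. By \eqref{eq:plantcond}, $p_\Omega(r)\geq c_KN^{-L/2}$ at $r_j=\|t_j\|^2$. Under Haar measure $O\T t$ has law $\mu_r$, so the lemma follows.
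\end{proof}

\section{Proof of Theorem~\ref{thm:contig}}\label{app:contig}

\paragraph*{The extension}
Let $b$ be the solution constructed in Lemma~\ref{lem:root}, and let $\mathcal F$ be the event that it has the stated properties. Put $\widetilde B=B/\rho^2$ and $Q=(I+\widetilde B)^{-1}-I$. Abbreviate $\Lc_1=\Lc_{I-aB}(s)$ and $\Lc_2(\cdot)=\Lc_{I+\widetilde B}(\cdot)$. Gaussian convolution gives
\[
 \Lc_{I+B}(e)=\int\phi_{\sigma^2I}(t-\rho e)\,\Lc_2(t)\,dt .
\]
Given $(x,b,J)$, draw $t$ with density proportional to this integrand. It is Gaussian, with mean $(I+\sigma^2Q)^{-1}\rho e$ and covariance $\sigma^2(I+\sigma^2Q)^{-1}$. This proves \eqref{eq:ext}. Draw each $j_n$ from its scalar conditional law given $(b_n,t_n)$. Call the resulting law $\P$. By \eqref{eq:KR}, for every event $\mathcal S$ determined by $(x,b,j,t,J)$,
\begin{equation}\label{eq:dom}
 \P(\mathcal S\cap\mathcal F)\leq\E_0\big[|\det(I-BD)|\,\Lc_1\Lc_2(t);\ \mathcal S\big].
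\end{equation}

\paragraph*{Comparison with a planted law}
We first show that $M(s,t)=O_P(N^{-1/2})$ under $\P$. By Lemma~\ref{lem:tight} and \eqref{eq:ext}, we may restrict to the event that
\[
 \|M(s,e)\|+|\tau(D)|\leq K/\sqrt N,\qquad |\tau(D^2)-\kappa_1|\leq C\delta,\qquad \|M(s,t)\|\leq C\sigma .
\]
On it, \eqref{eq:dom} and Lemmas~\ref{lem:sph} and~\ref{lem:haar} bound the $\P$-expectation of $e^{N\|M(s,t)\|^2}$ by $C_K$ times the $\E_0$-expectation of $e^{C'N\|M(s,t)\|^2}$. Here $C'$ does not depend on $\sigma$. Under $\E_0$ we have $t=\rho e+\sigma g$ with $g$ standard Gaussian. Given $(s,e)$ and $r\leq1$, the norm $\|M(s,t)\|$ therefore exceeds $r+CK/\sqrt N$ with probability at most $Ce^{-cNr^2/\sigma^2}$. For small $\sigma$ the expectation is bounded, which proves the claim.

Let $\mathcal T_K$ be the event that $\|M(s,t)\|+|\tau(D)|\leq K/\sqrt N$ and $|\tau(D^2)-\kappa_1|\leq C\delta$. Its $\P$-probability tends to one as $N\to\infty$ and then $K\to\infty$. On $\mathcal T_K$, Lemmas~\ref{lem:sph} and~\ref{lem:haar} give
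\begin{equation}\label{eq:second}
 \E_V\big[\Lc_1\Lc_2(t)\big]\leq C_K,\qquad \E_V\big[\det(I-BD)^2\,\Lc_1\Lc_2(t)\big]\leq C_K .
\end{equation}
Define a planted law $\Q$ as follows. The components $(x_n,b_n,j_n,t_n)$ are i.i.d.\ from the scalar model. Given them, $V$ has density proportional to $\Lc_1\Lc_2(t)$ with respect to Haar measure. By \eqref{eq:dom}, \eqref{eq:second} and Cauchy--Schwarz,
\[
 \P(\mathcal S\cap\mathcal F\cap\mathcal T_K)\leq C_K\,\Q(\mathcal S)^{1/2}.
\]
Hence $\P$ is contiguous to $\Q$.

\paragraph*{Conditions for planting}
Define $\Omega$ and $\Hc$ as in Algorithm~\ref{alg}, and let $\Sigma^{-1}$ be the compression of $\Omega^{-1}+Q$ to $\Hc$. Write $t=t^\perp+t^\parallel$ with $t^\perp\in\Hc$ and $t^\parallel\in\Hc^\perp$. The space $\Hc^\perp$ is spanned by the restrictions of $s$ to the $L$ classes. The function $s(b)$ is analytic and not identically zero, so $\E[s^2|j]>0$. By Lemma~\ref{lem:channel} and the central limit theorem, the following hold under $\Q$, and hence under $\P$:
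\begin{gather*}
 n_j=N\Pr(j)+O_P(\sqrt N),\qquad \|t^\parallel\|=O_P(1),\qquad \|t_j^\perp\|^2=n_j\omega_j+O_P(\sqrt N),\\
 \tau(\Omega-I)=O_P(N^{-1/2}),\qquad \tau\big((\Omega-I-D)^2\big)\leq C\sigma^4+o_P(1).
\end{gather*}
For small $\sigma$, regularity of $b$ gives $H(B,\Omega-I)\succeq c_1I$ w.h.p.\ under $\P$. Since $\|\widetilde B-B\|\leq C\sigma^2$, we also have $H(\widetilde B,\Omega-I)\succeq c_1I/2$. Now
\[
 \Omega^{-1}+Q=\Omega^{-1/2}H(\widetilde B,\Omega-I)\,\Omega^{-1/2}.
\]
So there is a constant $\zeta$ with $2\zeta I\preceq\Sigma\preceq\zeta^{-1}I$ w.h.p.\ under $\P$. We use this $\zeta$ in the algorithm, together with $\epsilon_0=\frac12\epsilon_1\min_j\Pr(j)$.

Under $\Q$, the matrix $V$ is Haar given $(b,j,t)$ and $V\T[s\ t]$. By (H2), $Q$ differs by bounded rank from a Haar-rotated copy $Q'$ that is independent of $(b,j,t)$. Let $P_j$ be the coordinate projection onto class $j$. For $r\in\{0,\pm N^{-1/2}\}$, the matrix $(\Omega^{-1}+rP_j)^{-1}-I$ has normalized trace $O_P(N^{-1/2})$. For small $\sigma$, it satisfies the hypotheses of Lemma~\ref{lem:haar} together with $\widetilde B$. That lemma shows that $\Omega^{-1}+rP_j+Q'$ is uniformly positive definite w.h.p., and that
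\[
 \log\det(\Omega^{-1}+rP_j+Q')=\log\det(\Omega^{-1}+rP_j)-\log\det(I+\widetilde B)+O_P(1).
\]
The left side is concave in $r$. Comparing its derivative at zero with the two difference quotients gives
\[
 \tr P_j(\Omega^{-1}+Q')^{-1}=n_j\omega_j+O_P(\sqrt N).
\]
For matrices with spectra in a fixed compact subset of $(0,\infty)$, changes of bounded rank alter these traces and log-determinants by $O(1)$. By contiguity, we obtain under $\P$
\begin{equation}\label{eq:det}
 \tr\Sigma_{jj}=n_j\omega_j+O_P(\sqrt N),\qquad \log\big[\det(I+\widetilde B)\det(\Sigma^{-1}\Omega|_{\Hc})\big]=O_P(1).
\end{equation}

Let $\mathcal G_K$ be the event that all of the following hold: the dimension conditions of Lemma~\ref{lem:plant}; condition \eqref{eq:plantcond} for $t^\perp$; the bounds $\|t^\parallel\|\leq K$ and $|\|s\|^2-N|\leq K\sqrt N$; and the bound $K$ on the absolute value of the logarithm in \eqref{eq:det}. Its $\P$-probability tends to one as $N\to\infty$ and then $K\to\infty$. It is invariant under $J\mapsto OJO\T$ for $O\in\mathcal O$. On $\mathcal G_K$, every $v\in\Hc$ satisfies
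\begin{equation}\label{eq:L2}
 \Lc_2(v)=\big[\det(I+\widetilde B)\det(\Sigma^{-1}\Omega|_{\Hc})\big]^{-1/2}\,\frac{\phi_\Sigma}{\phi_\Omega}(v)\leq C_K\,\frac{\phi_\Sigma}{\phi_\Omega}(v).
\end{equation}

\paragraph*{Comparison with the algorithm}
Let $\mathcal S$ be an event determined by $(b,j,t,J)$. Since $\log\Lc_2$ is quadratic with bounded Hessian, $\Lc_2(t)^2\leq C_K\Lc_2(t^\perp)\Lc_2(t+t^\parallel)$ on $\mathcal G_K$. On $\mathcal T_K\cap\mathcal G_K$, the bounds \eqref{eq:second} also hold with $t+t^\parallel$ in place of $t$. Cauchy--Schwarz in \eqref{eq:dom} therefore gives
\begin{equation}\label{eq:last}
 \P(\mathcal S\cap\mathcal F\cap\mathcal T_K\cap\mathcal G_K)^2\leq C_K\,\E_0\big[\Lc_1\Lc_2(t^\perp);\ \mathcal S\cap\mathcal G_K\big].
\end{equation}
On the right, write $J=OJ_0O\T$, where $J_0$ is an independent copy of $J$ and $O$ is Haar on $\mathcal O$. Since $Os=s$, the integrand becomes $\Lc_1\Lc_2(O\T t^\perp)$, with both factors evaluated at $J_0$.

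Put $R=I-aV_0B_0V_0\T$ and $\beta=s\T R^{-1}s$. The matrix $V_0$ drawn in line~\ref{line:J0} of Algorithm~\ref{alg} has the angular Gaussian density $(\det R)^{-1/2}(\beta/\|s\|^2)^{-N/2}$ with respect to Haar measure. The ratio of $\Lc_1$ to this density is
\[
 e^{\|s\|^2/2}\,\|s\|^{-N}\beta^{N/2}e^{-\beta/2}\leq\exp\Big(\frac N2\Big(\frac{\|s\|^2}N-1-\log\frac{\|s\|^2}N\Big)\Big)\leq C_K ,
\]
because the left side is largest at $\beta=N$. So we may replace the weight $\Lc_1$ by the law of $J_0$ in the algorithm. The covariance $\Sigma$ evaluated at $J_0$ is the one in line~\ref{line:Sigma}.

Given $(u,b,j,t)$, the maps $W_j$ in the algorithm satisfy $W_ju=t_j^\perp$ and have independent $\Norm(0,\omega_j)$ entries on $u^\perp$. By \eqref{eq:L2} and Lemma~\ref{lem:plant}, we may also replace the weight $\Lc_2(O\T t^\perp)$ by the law of $O$ in the algorithm. The right side of \eqref{eq:last} is thus at most
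\[
 C_K\big(\Pr\nolimits_{\rm alg}(\mathcal S)+o(1)\big).
\]
If $\Pr_{\rm alg}(\mathcal S_N)\to0$, letting $N\to\infty$ and then $K\to\infty$ gives $\P(\mathcal S_N)\to0$. This is the asserted contiguity. \hfill$\square$

\end{document}
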